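# Routing Disjoint Paths between Few Faces of a Planar Graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** The disjoint paths problem asks for pairwise vertex-disjoint paths that join $k$ given pairs of terminals. It is NP-complete on planar graphs. In 1991 Schrijver gave a polynomial-time algorithm for the case that the terminals lie on a fixed number $h$ of faces, with an exponent that grows with $h$. We show that the exponent can be made an absolute constant: on undirected planar graphs the problem is fixed-parameter tractable (FPT) in $h$ alone, for any number of terminals. We first prove that a solution can be rerouted until it has bounded complexity, apart from a few spirals whose numbers of turns can be estimated from the graph. We then determine which paths run together by a convex integer search on a product of trees.

## 1 Introduction

A single connection is easy to route through a network, but routing many connections that must not touch is hard, even in the plane [16]. In applications such as single-layer circuit layout the terminals are not scattered arbitrarily. They sit on the boundaries of a few modules, each of which may carry many of them. It is therefore natural to measure an instance by the number $h$ of faces that cover the terminals, rather than by the number $k$ of terminal pairs.

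The parameter $k$ is well understood. The problem is FPT in $k$ on all graphs [20]. It can be solved in $2^{O(k^2)}n$ time on planar graphs [15,4] and in $2^{O(k^2+g^2)}n$ time on surfaces of Euler genus $g$ [5]. Cavallaro et al. [3] recently reduced the dependence on $k$ when the terminals have small bidimensionality, which includes terminals on few faces. Their running time is still exponential in $k$.

Less is known about the parameter $h$. Robertson and Seymour [19] solved the cases of one and two faces. Schrijver [23] showed how to find disjoint paths of a prescribed homotopy class, and obtained a polynomial-time algorithm for each fixed $h$ by enumerating the classes. The parameterization was taken up again by Verbeek [25], but to our knowledge it has remained open whether the exponent must depend on $h$. Related problems point both ways. Shortest non-crossing walks, which may share vertices and edges, can be found in $2^{O(h^2)}n\log k$ time [10]. For Steiner Tree [12] and Multiway Cut [18,17], however, the exponent has to grow with $h$ under the Exponential Time Hypothesis.

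The difficulty is two-fold. Firstly, the paths form few bundles, but these may have very different widths, and the graph may force them to spiral many times. Secondly, the bundles are not determined by the input, since a face may lie between any two neighboring paths that end on other faces. Each of these choices has polynomially many options, and their number grows with $h$.

**Contributions.** We give a deterministic algorithm that solves the problem on undirected planar graphs in $F(h)\cdot n^{O(1)}$ time for a computable function $F$ (Theorem 1). Since $h\le 2k$, this also contains fixed-parameter tractability in $k$ on planar graphs.

In Section 3 we adapt the cut condition of Frank and Schrijver [11,23] to our setting. In Section 4 we use it to reroute a solution into one of few shapes. Shortcutting along shortest paths follows Erickson and Nayyeri [10], but we have to show that the shortcuts respect vertex capacities. Winding was previously controlled by reference paths in rings [7,15], with errors that depend on $k$. We use a weighted distance function instead, whose error does not depend on the widths of the bundles. In Section 5 we determine the bundles and obtain the algorithm. The proofs of four auxiliary lemmas are in the appendix.

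## 2 Preliminaries

**Problem 1 (Few-Face Disjoint Paths).** Given an undirected plane graph $G$ with $n$ vertices, terminal pairs $(s_1,t_1),\dots,(s_k,t_k)$, and $h$ faces that together are incident to all terminals, does $G$ contain pairwise vertex-disjoint paths joining $s_i$ to $t_i$ for all $i$?

A quantity is *bounded* if it is at most a computable function of $h$. *FPT time* means a bounded multiple of $n^{O(1)}$.

**The surface.** Components can be treated separately, and $h=1$ is covered by [23]. We thus assume that $G$ is connected, that $h\ge2$, and that each of the $h$ faces is assigned at least one terminal. Removing a small disc from each of these faces gives a sphere $\Sigma$ with $h$ holes. We join every terminal to its hole by a pendant edge and make the new end the terminal. All faces of $G$ in $\Sigma$ are now discs. Let $\tilde\Sigma$ be the universal cover and $\pi$ its group of deck transformations.

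We will use the following consequence of Euler's formula.

> (P) On a sphere with $p\ge3$ holes, disjoint arcs between boundary points, none of which cuts off a disc, form at most $3p-6$ classes of parallel arcs.

**Lengths.** The medial graph of $G$ divides $\Sigma$ into *cells*, one for each vertex and one for each face. Curves are in general position with respect to it. Passing from a vertex cell to a face cell, or conversely, is a *step* and has length $1/2$. Two consecutive steps from a face cell to a face cell form a *move*. We write $|\gamma|$ for the length of a curve $\gamma$, and $\operatorname{dist}$ for the resulting distance in $\tilde\Sigma$.

Between any two consecutive terminals of a hole, a segment of the boundary lies in a face cell. We call it a *gap*, and we call its points and their lifts *gap points*.

**Spokes.** Choose a gap $b_j$ on the $j$-th hole. From a breadth-first search tree of the cells we obtain disjoint simple arcs $a_2,\dots,a_h$, the *spokes*, such that $a_j$ is a shortest curve in $\Sigma$ from $b_1$ to $b_j$. Every subarc of a spoke is then a shortest curve between its ends. Consequently, any two points of $\tilde\Sigma$ are joined by a shortest curve that crosses each lifted spoke at most once. Cutting $\Sigma$ along the spokes gives a disc, whose lifts we call *chambers*.

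**Systems and models.** A *system* consists of disjoint simple arcs in $\Sigma$ from $s_i$ to $t_i$, for $i=1,\dots,k$, up to isotopy. The arcs need not lie in $G$. Their lifts divide $\tilde\Sigma$ into regions, which are the vertices of a tree with one edge for each lifted arc. Mapping each gap point to its region gives an instance of the following notion.

**Definition 1.** A *model* $A$ consists of a tree $T$ and a map $\beta$ from the lifted gaps to the vertices of $T$. The edges of $T$ are oriented and carry labels from $\{1,\dots,k\}$. The group $\pi$ acts on $T$, preserving orientations and labels, and $\beta$ is equivariant. As we walk along the boundary, $\beta$ moves forward along an edge labeled $i$ at each lift of $s_i$, and backward along such an edge at each lift of $t_i$. For gap points $u,v$ we put $A(u,v)=d_T(\beta u,\beta v)$.

**Definition 2.** A *potential* for a model is an equivariant map $f$ from the lifted cells to the vertices and edge midpoints of $T$. It sends face cells to vertices, agrees with $\beta$ on the gaps, and changes by at most $1/2$ in each step. A model with a potential is *feasible*.

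For a system, $A(u,v)$ is the number of lifted arcs that separate $u$ from $v$.

The algorithm works with a second kind of model. A *labeling* $\rho$ maps the homotopy classes of curves between gaps multiplicatively to the free group on $x_1,\dots,x_k$. It maps the boundary segment that passes $s_i$ to $x_i$, and the one that passes $t_i$ to $x_i^{-1}$. A labeling is specified by the words $\rho(a_j)$, subject to the single relation given by the boundary of the cut disc. It defines a model on the Cayley tree, in which $A(u,v)$ is the reduced length of the word of a curve from $u$ to $v$.

Recording the crossings with a system $A$ gives a labeling $\rho_A$. The tree of $A$ maps equivariantly to the Cayley tree, edges to edges, so $\rho_A$ is feasible whenever $A$ is.

## 3 Testing a Fixed Homotopy Class

Feasibility is governed by a cut condition with a parity correction. In every model, $d_T(y,gy)\bmod 2$ is independent of the vertex $y$ and defines a homomorphism on $\pi$. On a loop around a hole it counts the terminals of that hole. Such loops generate $\pi$, so the homomorphism is the same for all models.

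A curve from a face cell $z$ to $gz$ is an *odd loop* if its length and $d_T(y,gy)$ have different parities. Let $\operatorname{odd}(\gamma)$ be the maximum number of non-overlapping subcurves of $\gamma$ that are odd loops. The next lemma is a variant of Schrijver's theorem [23]. We prove it in Appendix A in the form we need.

**Lemma 1.**

(a) The paths of a solution form a feasible system. If some model is feasible, then the instance has a solution.

(b) A model $A$ is feasible if and only if every curve $\gamma$ in $\tilde\Sigma$ between gap points $u,v$ satisfies
$$A(u,v)\le|\gamma|-\tfrac12\operatorname{odd}(\gamma).\tag{1}$$

A move is *idle* for a potential $f$ if $f$ has the same value at both of its ends. Let $\operatorname{idle}(\gamma)$ count these moves. By parity, every odd loop contains an idle move. Moreover, $A(u,v)\le|\gamma|-\operatorname{idle}(\gamma)$ if $f$ is a potential for $A$. This gives our tool for rerouting.

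**Corollary 1.** Let $f$ be a potential for $A$. A model $A'$ is feasible if one of the following holds.

(i) $A'(u,v)\le|\gamma|-\frac12\operatorname{idle}(\gamma)$ for all curves $\gamma$ between gap points $u,v$.

(ii) $2A'(u,v)\le A(u,v)+\operatorname{dist}(u,v)$ for all gap points $u,v$.

Condition (1) can be tested efficiently (see Appendix A).

**Lemma 2.** Given a labeling, we can in polynomial time either confirm that it is feasible, or find a curve $\gamma$ with $o$ non-overlapping odd loops whose reduced word is longer than $|\gamma|-o/2$.

## 4 Rerouting a Solution into One of Few Shapes

We now simplify a feasible system in three stages. In Section 4.1 we exclude large grids formed by the system and the spokes. In Section 4.2 we deduce that all remaining complexity is in a few spirals. In Section 4.3 we adjust their numbers of turns.

Let $\Sigma^\circ$ be $\Sigma$ without a thin collar of the boundary. A *banded drawing* of a system uses at most $6h$ disjoint thin rectangles in $\Sigma^\circ$, the *bands*, whose short sides lie on $\partial\Sigma^\circ$. Each arc either stays in the collar, or leaves it once to run lengthwise through a band. Every band is used, and no arc meets a spoke in the collar. The center line of a band is its *core*. The *complexity* of the drawing is the number of crossings between cores and spokes.

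Every system has a banded drawing. To see this, punch a tiny extra hole next to each $b_j$. Push the arcs that cut off a disc into the collar, and use one band for each class of parallel arcs among the rest. By (P) there are at most $6h$ classes.

From now on we assume that the instance has a solution. Among all banded drawings of feasible systems we fix one of minimum complexity, and we call its system $A$.

The spokes cut $\Sigma^\circ$ into a disc and the cores into *chords*. No chord has both ends on the same side of the same spoke, since an innermost such chord could be pushed across. Hence every lifted arc crosses every lifted spoke at most once.

A *tile* is the quadrilateral between two consecutive chords that join the same two spoke sides. A *grid of size $r$* is an embedded rectangle made of $r\times r$ tiles. It has $r+1$ *columns* on cores and $r+1$ *rows* on spokes.

### 4.1 Removing Large Grids

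Bands have different widths, so a rerouted band cannot simply use a piece of another one. We keep track of this with word equations, a connection used for normal curves in [22].

A *quadratic equation* equates two sequences of *items*. Each item is a letter, a variable, or the reversal of a variable, and every variable occurs exactly twice. A solution assigns words to the variables such that both sides spell the same word. One solution is *smaller* than another if no variable contains more copies of any letter, and some variable is shorter.

**Lemma 3.** There is a computable function $r_0$ with the following property. If a quadratic equation has at most $L$ items over $B$ letters, and a solution spells a word longer than $r_0(L,B)$, then the equation has a smaller solution.

The proof is in Appendix B. We put $r=\max\{6h,\ r_0(18h+18,6h)\}$.

**Lemma 4.** The drawing of $A$ contains no grid of size $r$.

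*Proof.* Suppose it does. Seven rows of the grid lie on the same spoke $a$. Take the first and the last of them along $a$. Let $Q$ be the part of the grid between these two rows, widened slightly to contain the bands of all columns. The two rows are the top and the bottom of $Q$. Let $M$ be the number of arc segments through $Q$. Along $a$, there are at least $5M$ crossings with $A$ between the top and the bottom.

*The new system.* Consider the core segments outside $Q$ that have both ends on $Q$. Punch a tiny hole next to each corner of $Q$. None of the segments cuts off a disc from $\Sigma^\circ\setminus Q$, since its lift would cross a lifted spoke twice. By (P) they form at most $3h+9$ classes of parallel segments. The ends of each class occupy two intervals of consecutive columns.

Label every column by its band, and read the labels along the top and along the bottom. This gives a quadratic equation with one variable for each class. It has one letter item for each of the at most $12h$ segments that join $Q$ to $\partial\Sigma^\circ$. The drawing provides a solution that spells a word of length $r+1$. Let us take a smaller solution from Lemma 3.

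In each class, keep as many segments as the new value has letters, and relabel them accordingly. Join the ends by parallel segments through $Q$, and discard closed curves. Labels are constant along the resulting curves, so each of the remaining curves joins the two ends of one band. Thickening these curves gives a banded drawing of a system $A'$. Its complexity is smaller, because there are fewer columns in $Q$ and no new crossings outside.

In each class, no band occurs more often than before, so the number of arc segments in the class has not grown. Hence $A'$ also has a drawing that is contained in that of $A$ outside $Q$, and that has at most $M$ top-to-bottom segments inside $Q$. We show that $A'$ is feasible, which contradicts the choice of $A$.

*A comparison curve.* Let $f$ be a potential for $A$, and let $\gamma$ be a curve between gap points $u,v$. Let $\tilde a_1,\dots,\tilde a_N$ be the lifted spokes that separate $u$ from $v$, in order. Let $z_i$ be the last crossing of $\gamma$ with $\tilde a_i$. Let $y_i$ be the value of $f$ on the last face cell that $\gamma$ visits up to $z_i$.

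The lifted arcs that cross $\tilde a_i$ form a path $I_i$ in $T$. Let $\varphi_i$ be the vertex of $I_i$ nearest to $y_i$, and put $\delta_i=d_T(y_i,\varphi_i)$. Choose a point $w_i$ of $\tilde a_i$ in the region $\varphi_i$. Join $u,w_1,\dots,w_N,v$ to a curve $\gamma'$, such that each piece stays in one chamber and crosses each lifted arc at most once.

A *pass* is a maximal subcurve of $\gamma'$ in a lift of $Q$. It is *long* if it joins the top to the bottom, in which case it runs from some $w_i$ to some $w_j$. Let $P$ be the number of long passes. Discard all indices that lie strictly inside a long pass. Let $S$ be the length of the walk in $T$ that visits $\beta u$, the remaining $y_i$ in order, and $\beta v$.

The corresponding walk through the $\varphi_i$ has length at most $S$. Indeed, fix a lifted arc $e$. If $e$ crosses $\tilde a_i$, then $\varphi_i$ and $y_i$ are on the same side of $e$. The other indices form an initial run with $\varphi_i$ on the side of $u$, and a final run with $\varphi_i$ on the side of $v$. So replacing the $y_i$ by the $\varphi_i$ does not increase the number of times the walk traverses $e$.

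*Crossings with $A'$.* A pass that is not long can be pushed just outside $Q$, around the side that avoids the bottom or the side that avoids the top. It then crosses only segments of $A$ that separate its ends in $Q$, which it crossed before. A long pass can be redrawn inside $Q$ to cross at most $M$ segments of $A'$. Therefore
$$A'(u,v)\le S+PM.\tag{2}$$

*The length of $\gamma$.* Consider a long pass from $w_i$ to $w_j$. Both $\tilde a_i$ and $\tilde a_j$ are lifts of $a$, so $g\tilde a_j=\tilde a_i$ for some $g\in\pi$. The vertices $\varphi_i$ and $g\varphi_j$ are at least $5M$ apart on $I_i$, while $d_T(\varphi_i,\varphi_j)\le M$. Thus
$$d_T(y_i,gy_j)\ \ge\ \delta_i+\delta_j+5M\ \ge\ d_T(y_i,y_j)+4M.$$

Since $a$ is a shortest curve in $\Sigma$, the subarc of $\tilde a_i$ from $z_i$ to $gz_j$ is no longer than the part of $\gamma$ from $z_i$ to $z_j$. Following $f$ along this subarc shows that this part of $\gamma$ has length at least $d_T(y_i,gy_j)-1$.

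Let $\gamma_{ij}$ be the part of $\gamma$ between the face cells that define $y_i$ and $y_j$. It is shorter by at most $1/2$, so $|\gamma_{ij}|\ge d_T(y_i,y_j)+2M$. We also have $|\gamma_{ij}|-\operatorname{idle}(\gamma_{ij})\ge d_T(y_i,y_j)$. Averaging the two gives
$$|\gamma_{ij}|-\tfrac12\operatorname{idle}(\gamma_{ij})\ge d_T(y_i,y_j)+M.$$

All other parts of $\gamma$ between consecutive remaining indices, or at its two ends, satisfy this inequality without the term $M$. Summing up, $|\gamma|-\frac12\operatorname{idle}(\gamma)\ge S+PM$. By (2) and Corollary 1(i), $A'$ is feasible. ∎

### 4.2 Isolating the Spirals

For a simple closed curve $c$, let $\Delta_c$ be a Dehn twist about $c$. We fix its direction in Section 4.3. We call $c$ *simple to describe* if it crosses the spokes at least once and at most $r$ times, and none of its chords has both ends on the same spoke side.

**Lemma 5.** There is a bounded number $N_0$ such that
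$$A=\Delta_{c_1}^{\mu_1}\cdots\Delta_{c_J}^{\mu_J}A_0$$
for some integers $\mu_i$ and $J\le2h$. Here $A_0$ has a banded drawing of complexity at most $N_0$, and $c_1,\dots,c_J$ are disjoint, pairwise non-isotopic, and simple to describe.

*Proof.* Group the chords that join the same two spoke sides, and put each chord with an end on $\partial\Sigma^\circ$ in a group of its own. There are at most $K=2h^2+12h$ groups. So at most $K+1$ regions between chords are not tiles, and at most $4K$ crossings are corners of such regions. A crossing is *deep* if its distance from all these corners, in the graph formed by the cores and spokes, exceeds $20r$. At most $4K\cdot5^{20r}$ crossings are not deep.

Regard the tiles as unit squares. For a deep crossing $z$ there is a local isometry $\psi\colon[-10r,10r]^2\to\Sigma^\circ$ that maps the origin to $z$, the vertical grid lines to cores, and the horizontal ones to spokes. By Lemma 4, $\psi(y)=\psi(y')$ for two distinct points of $[0,r]^2$.

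Near $y$ we then have $\psi\circ\iota=\psi$ for an isometry $\iota$ of the plane with $\iota(y)=y'$. This identity extends to the convex set on which both sides are defined. As $\iota$ preserves the grid, the horizontal direction, and the orientation, it is an integer translation or a half-turn. A half-turn would contradict local injectivity at its center. So $\psi$ has a nonzero integer period $v$ with $\|v\|_\infty\le r$, and we choose one of minimum norm.

Let $c_z$ be the image of the segment from $0$ to $v$. This is a straight closed curve. It is simple, because a self-intersection would give a shorter period. Both coordinates of $v$ are nonzero, since neither cores nor spokes are closed. Thus $c_z$ crosses the cores at most $r$ times and is simple to describe.

If two curves $c_z$ and $c_{z'}$ meet, then lifting $c_{z'}$ through $\psi$ gives a period $v'$ of $\psi$. Were $v$ and $v'$ independent, $\psi$ would induce a local homeomorphism from a torus to the sphere, which is impossible. So they are parallel and $c_z=c_{z'}$.

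The distinct curves $c_z$ are therefore disjoint. They cut $\Sigma^\circ$ into pieces that are arranged as a tree. At most $K+1$ pieces contain a region that is not a tile. Every other piece is flat with straight boundary, and is a cylinder by the Gauss–Bonnet theorem. Merging consecutive cylinders, we find at most $K$ disjoint closed cylinders, possibly of height zero, that contain all deep crossings.

Each cylinder is traversed by at most $r$ parallel straight core segments and at most $r$ parallel straight spoke segments. Apply a power of the Dehn twist to the cores and straighten them, so that they wind at most once relative to the spokes. This leaves at most $2r^2$ crossings in the cylinder. The result is $A_0$, with $N_0=4K\cdot5^{20r}+2r^2K$. Finally we combine the twists about isotopic curves, after which at most $2h$ curves remain. ∎

### 4.3 Choosing the Number of Turns

The exponents $\mu_i$ need not be small, because the graph may force a spiral. We show that they can be chosen close to numbers that depend only on $G$ and $c_i$.

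Let $c$ be simple to describe, with $q\le r$ spoke crossings. Fix a lift $\tilde c$ and a generator $\tau$ of its stabilizer, and call the two sides of $\tilde c$ *inner* and *outer*. We let $\Delta_c$ make a curve that crosses from the inner to the outer side run once around $c$ against the direction of $\tau$.

The chambers met by $\tilde c$ form a strip $X$ with an inner and an outer boundary line. Fix a lifted spoke $\tilde a$ that crosses $\tilde c$, with inner end $u_0$ and outer end $u_1$. Put $\sigma(z)=j$ if $z$ lies on $\tau^j\tilde a$, or between $\tau^j\tilde a$ and $\tau^{j+1}\tilde a$.

For $z\in X$ let $\lambda(z)=\operatorname{dist}(z,\tau z)$. This is a positive integer, attained by a curve in $X$. Its maximum $\Lambda$ on $X$ is $O(rhn)$, and we put $\kappa=1+\ln\Lambda$. A step from $z$ to $z'$ in $X$ receives the *weight*
$$\frac1{2\max\{\lambda(z),\lambda(z')\}}.$$
Let $W$ be the resulting weighted distance in $X$.

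**Lemma 6.** There are a function $\xi$ on $X$ and a number $\hat\mu(c)\in[-n,n]$ such that $|\xi(z)-\xi(z')|\le W(z,z')$ for all $z,z'$, and
$$|\xi-\sigma|\le2\kappa\ \text{ on the inner line},\qquad|\xi-\sigma-\hat\mu(c)|\le2\kappa\ \text{ on the outer line}.\tag{3}$$
Both $\Lambda$ and $\hat\mu(c)$ can be computed in FPT time.

*Proof.* Consider a closed curve of length $\ell$ that winds once around the annulus $X/\tau$. We have $\lambda\le\ell$ along it, so its weight is at least $1$. A closed curve that winds $j$ times splits at its self-crossings into simple loops, at least $|j|$ of which wind once. Hence $W(z,\tau^jz)\ge|j|$.

We may therefore define
$$\xi(z)=\min_{j\in\mathbb Z}\bigl(j+W(\tau^ju_0,z)\bigr),\qquad\hat\mu(c)=\xi(u_1).$$
Then $\xi(u_0)=0$, $\xi(\tau z)=\xi(z)+1$, and $|\xi(z)-\xi(z')|\le W(z,z')$. Following $\tilde a$ gives $|\hat\mu(c)|\le n$. The values of $\lambda$ are found by breadth-first search in $q+1$ consecutive chambers. The function $\xi$ is found by a shortest-path computation in $X/\tau$, in which crossing $\tilde a$ is charged $\pm1$.

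Now take a shortest curve in $X$ from $z$ to $\tau z$, of length $\ell=\lambda(z)$. By the triangle inequality, the point reached after $i$ steps has $\lambda\ge|\ell-i|$. So the curve has weight at most $1+\frac12+\dots+\frac1\ell\le\kappa$.

Let $z$ be on the inner line with $\sigma(z)=0$. The points $u_0,z,\tau u_0,\tau z$ appear on that line in this order. Hence the shortest curves from $u_0$ to $\tau u_0$ and from $z$ to $\tau z$ meet, and $|\xi(z)|\le2\kappa$. Translating by $\tau$ gives the first part of (3). The second part follows in the same way from $u_1$. ∎

Let $A$ be any system, drawn with the minimum number $m$ of crossings with $c$. If $m=0$, twisting about $c$ does not change $A$, so assume $m\ge1$. The lifted arcs that cross $\tilde c$ form a line $L$ in $T$, which $\tau$ translates by $m$. Number the vertices of $L$ in the direction of $\tau$. For a gap point $u$, let $\chi(u)$ be the number of the vertex of $L$ nearest to $\beta u$.

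Each of these arcs has one inner and one outer end. So $\chi$ is monotone in the boundary order of the gap points on either side, and it grows by $m$ under $\tau$. We define the *twisting* of $A$ as $\theta(A)=(\chi(u_1)-\chi(u_0))/m$. For all inner gap points $u$ and outer gap points $v$, monotonicity gives
$$\left|\frac{\chi(v)-\chi(u)}m-\bigl(\sigma(v)-\sigma(u)\bigr)-\theta(A)\right|\le1.\tag{4}$$

**Lemma 7.** Let $A$ be feasible. If $\theta(A)-\hat\mu(c)\ge5\kappa+2q+5$, then $\Delta_c^{-1}A$ is feasible. If $\hat\mu(c)-\theta(A)\ge5\kappa+2q+5$, then $\Delta_cA$ is feasible.

*Proof.* The two statements are symmetric, and we prove the first. Put $A'=\Delta_c^{-1}A$, let $f$ be a potential for $A$, and fix gap points $u,v$. Let $\tilde c_1,\dots,\tilde c_\ell$ be the lifts of $c$ that separate $u$ from $v$, in order.

Each $\tilde c_i$ has its own translates $L_i$, $X_i$ and $\chi_i$ of $L$, $X$ and $\chi$. Let $N_i$ be the value of $\chi_i$ at the outer one of $u,v$ minus its value at the inner one. Call $i$ *good* if $N_i\ge2m$, and *bad* otherwise. Let $b$ be the number of bad indices.

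*Twisting costs at most $m$ for each bad index.* Let $\tau_i$ be the conjugate of $\tau$ that stabilizes $\tilde c_i$ if $u$ is inner for $\tilde c_i$, and its inverse otherwise. By the definition of the twist,
$$A'(u,v)=d_T(\beta u,\ \tau_1^{-1}\cdots\tau_\ell^{-1}\beta v).$$

The line $L_i$ meets the path from $\beta u$ to $\beta v$, since an arc that separated them would put $u$ and $v$ on the same side of $\tilde c_i$. Write the intersection as an interval $[\alpha_i,\omega_i]$ of the path. It has length $|N_i|$.

An edge of the path before $\alpha_i$ is an arc that separates $u$ from $\tilde c_i$, and hence from all later lifts. So the $\alpha_i$ are non-decreasing, and symmetrically so are the $\omega_i$.

Two distinct lines $L_i,L_j$ share at most $m$ edges. Otherwise $\tau_i$ and $\tau_j^{\pm1}$ would agree on an edge. Only the identity fixes a lifted arc, so the two lifts of $c$ would have the same stabilizer and coincide. It follows that $\alpha_j\ge\omega_i-m$ for $i<j$.

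Put $\alpha_i'=\alpha_i+m=\tau_i\alpha_i$ for good $i$, and $\alpha'_i=\alpha_i$ for bad $i$. The points $\alpha_1,\alpha_1',\alpha_2,\alpha_2',\dots$ then occur in this order on the path. The triangle inequality gives
$$A'(u,v)\le d_T(\beta u,\alpha_1)+\sum_{i\le\ell}d_T(\alpha_i,\tau_i^{-1}\alpha_i')+\sum_{i<\ell}d_T(\alpha_i',\alpha_{i+1})+d_T(\alpha_\ell',\beta v).$$
The terms of the first sum are $0$ for good $i$ and $m$ for bad $i$. Hence
$$A'(u,v)\le A(u,v)+bm.\tag{5}$$

*Each bad index provides slack.* Let $\gamma$ be a shortest curve from $u$ to $v$ that crosses each lifted spoke at most once. For each half-edge of the path from $\beta u$ to $\beta v$, mark the first step of $\gamma$ in which $f$ traverses it. Exactly $2(\operatorname{dist}(u,v)-A(u,v))$ steps remain unmarked.

Let $i$ be bad, and translate so that $\tilde c_i=\tilde c$. The curve $\gamma$ meets $X$ in a single subcurve between the two boundary lines. Its ends have the same values of $\sigma$ as $u$ and $v$. By (3) and (4), the value of $\xi$ at its inner end exceeds the value at its outer end by at least $\theta(A)-\hat\mu(c)-N_i/m-4\kappa-1$. Since $N_i<2m$, we have $-N_i\ge|N_i|-4m$. So the weight of the subcurve is at least
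$$\theta(A)-\hat\mu(c)+|N_i|/m-4\kappa-5.$$

For an upper bound on this weight, note that
$$\lambda(z)\ge d_T(f(z),\tau f(z))=m+2d_T(f(z),L).$$
Every step thus weighs at most $1/(2m)$, and the marked steps on $L$ weigh at most $|N_i|/m$ in total. The other marked steps lie on two branches that leave $L$. On each branch, the step for the $j$-th half-edge weighs at most $1/(2(m+j))$, and it can occur in $X$ only if $m+j\le\Lambda$. These steps weigh at most $\kappa$ in total.

If the subcurve has $w_i$ unmarked steps, we conclude that
$$\frac{w_i}{2m}\ge\theta(A)-\hat\mu(c)-5\kappa-5\ge2q.$$
Each chamber belongs to at most $q$ translates of $X$. So $\gamma$ has at least $4bm$ unmarked steps, that is, $\operatorname{dist}(u,v)-A(u,v)\ge2bm$. Together with (5), this is the condition of Corollary 1(ii). ∎

We can now state the outcome of this section. Let $\kappa_i$ be the value of $\kappa$ for $c_i$.

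**Proposition 1.** If the instance has a solution, then there is a feasible system of the form given in Lemma 5 in which, for all $i$,
$$|\mu_i-\hat\mu(c_i)|\le5\kappa_i+2r+N_0+8.\tag{6}$$

*Proof.* Fix $A_0$ and the curves from Lemma 5, and consider $c=c_i$. If $m=0$, we may choose $\mu_i$ freely. Otherwise we claim that, for all choices of the exponents, $\phi=\prod_j\Delta_{c_j}^{\mu_j}$ satisfies
$$|\theta(\phi A_0)-\mu_i|\le N_0+3.$$

First, $|\theta(A_0)|\le N_0+1$. Otherwise $\tilde a$ would cross more than $N_0$ lifts of one arc of $A_0$.

Next, $\phi$ is supported in disjoint annuli around the $c_j$. Their lifts divide $\tilde\Sigma$ into pieces. Let $\tilde\phi$ be the lift of $\phi$ that is the identity on the piece next to $\tilde c$ on the inner side. It commutes with $\tau$.

An inner gap point $u$ lies either in this piece or behind a lifted annulus that borders it. The gap points behind such an annulus form an interval that is invariant under $\tilde\phi$ and disjoint from its $\tau$-translate. So $\tilde\phi^{-1}u$ lies between $\tau^{-1}u$ and $\tau u$. The same holds on the outer side for $\tau^{-\mu_i}\tilde\phi^{-1}$. By monotonicity of $\chi$, we get $|\theta(\phi A_0)-\theta(A_0)-\mu_i|\le2$, and the claim follows.

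Consequently, as long as (6) fails for some $i$, Lemma 7 lets us move $\mu_i$ one unit toward $\hat\mu(c_i)$ while preserving feasibility. The twists commute, so the other exponents are unaffected. ∎

## 5 Few-Face Disjoint Paths is Fixed-Parameter Tractable

Proposition 1 leaves few options for the curves, the exponents, and the way in which the cores of $A_0$ cross the spokes. It does not tell us which arcs belong to which band. We encode this information by a bounded number of vertices in a forest, and then search for these vertices.

**Preparation.** Regard the boundary of each hole as a cycle whose vertices are the gaps and whose edges are the terminals. Glue the edge $s_i$ to the reversed edge $t_i$ for every $i$, and call the resulting graph $D$. Its edges are the letters $x_i$.

Now take any system, and a connected component $C$ of the union of its arcs and the holes. Tracing the faces of $C$ shows that the corresponding component of $D$ is the planar dual of $C$, with the holes as vertices of $C$. This has two consequences.

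* For every curve in $\Sigma$, the arcs of $C$ that it crosses form a walk in this component of $D$.
* If we fix a spanning forest $U$ of $D$, then at most $h-1$ edges lie outside $U$. We reject the instance if there are more.

We call the edges outside $U$ *special*. Their ends and the vertices $b_j$ are the *anchors*, of which there are at most $3h$.

**Templates.** We use at most $12h$ *variables*, each assigned to a tree of $U$. A *placement* $p$ maps every variable to a vertex of its tree.

A *formal word* is a sequence of special letters, their inverses, and *links* $[y,y']$. Here $y$ and $y'$ are variables or fixed vertices that belong to the same tree. Under a placement, a link evaluates to the word along the path in $U$ from $y$ to $y'$.

We *simplify* a formal word by exhaustively applying three rules: replace $[y,y'][y',y'']$ by $[y,y'']$, delete $[y,y]$, and cancel a special letter against an adjacent inverse. No rule changes the value under any placement.

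A *template* consists of the variables and of one formal word for each spoke, with at most $2hN_0$ items and with anchors as its only fixed vertices. The number of templates is bounded. The loop around hole $j$ based at $b_j$ is a known walk in $D$, so it also has a formal word on anchors. We keep a template only if the boundary of the cut disc simplifies to the empty word. Then every placement turns the template into a labeling.

A *guess* consists of a template and a product $\phi$ of Dehn twists as in Proposition 1. For a curve $\gamma$ between gaps, write $\phi^{-1}\gamma$ as a product of spokes and loops around holes, preceded and followed by one boundary segment. Substituting and simplifying gives a formal word $w_\gamma$. Its fixed vertices are anchors and the two end gaps of $\gamma$.

Let $\rho_p(\gamma)$ be the value of $w_\gamma$ under $p$. Then $\rho_p$ is a labeling. Let $\operatorname{cost}_\gamma(p)$ be the number of special letters in $w_\gamma$, plus the sum of the distances in $U$ spanned by its links. This is an upper bound on the reduced length of $\rho_p(\gamma)$.

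**Lemma 8.** If the instance has a solution, then there are a guess and a placement $p^*$ such that $\rho_{p^*}$ is feasible and, for every $\gamma$, the reduced length of $\rho_{p^*}(\gamma)$ equals $\operatorname{cost}_\gamma(p^*)$.

*Proof.* Let $\phi A_0$ be the system from Proposition 1. The arcs of one band join the same holes, so crossing the band is a walk in $D$ with distinct edges. Introduce one variable for each vertex of $D$ that is an end of such a walk and is not an anchor. Let $p^*$ map each variable to its vertex. Thus distinct variables and anchors have distinct positions under $p^*$.

Splitting the walks at special edges gives at most $2h$ items for each crossing of a core with a spoke. This yields a template that evaluates to $\rho_{A_0}$ under $p^*$. With $\phi$ it gives $\rho_{p^*}=\rho_{\phi A_0}$, which is feasible.

Consider the formal word of a curve. Under $p^*$, its items in each component of $D$ form a walk, and the three rules preserve this property. Two adjacent links in the same tree therefore meet in the same variable or anchor, and so they are merged. After simplification, adjacent links thus lie in different trees and use different letters.

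Moreover, every remaining link evaluates to a nonempty reduced word. The only possible exceptions are a first and a last link that contain an end gap of the curve. So no cancellation occurs when the simplified word is evaluated under $p^*$, which proves the claim about the length.

The same argument applies to the boundary of the cut disc, whose formal word contains only variables and anchors. Its value is trivial, so it simplifies to the empty word, and the template is kept. ∎

**Searching for a placement.** A *constraint* is an upper bound on a non-negative integer combination of distances in $U$ among variables and fixed vertices. The following lemma, proved in Appendix C, solves systems of constraints that are revealed one at a time.

**Lemma 9.** Suppose there is a bounded number of variables. Suppose also that an oracle, given a placement, in FPT time either accepts it or returns a violated constraint with a bounded number of fixed vertices. Then in FPT time we can either find an accepted placement, or determine that no placement satisfies all returned constraints.

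We now have all the parts of the algorithm.

**Theorem 1.** Few-Face Disjoint Paths can be solved deterministically in $F(h)\cdot n^{O(1)}$ time for a computable function $F$. Within the same bound we can find the paths if they exist.

*Proof.* We enumerate all guesses. The families $c_1,\dots,c_J$ are determined by their chords in the cut disc, so their number is bounded. For each family we compute the numbers $\hat\mu(c_i)$ by Lemma 6 and try all exponents that satisfy (6). The number of guesses is thus a bounded multiple of $(\log n)^{2h}$, which is at most a bounded multiple of $n$. The exponents are at most a bounded multiple of $n$, so all words can be written down in FPT time.

For each guess we run Lemma 9 with the following oracle. Given $p$, it applies Lemma 2 to $\rho_p$ and accepts if $\rho_p$ is feasible. Otherwise it obtains a curve $\gamma$ with $o$ odd loops and returns the constraint
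$$\operatorname{cost}_\gamma(\cdot)\le\lfloor|\gamma|-o/2\rfloor.$$
This constraint has at most $3h+2$ fixed vertices. It is violated by $p$, since the cost is at least the reduced length. We answer yes if and only if some placement is accepted.

If a placement is accepted, then the instance has a solution by Lemma 1(a). Conversely, suppose that it has a solution, and consider the guess from Lemma 8. By that lemma and Lemma 1(b), $p^*$ satisfies every constraint that the oracle can return. So the search must end with an accepted placement.

Deleting an edge never increases the number of faces needed to cover the terminals. We can therefore find the paths by deleting edges one at a time, as long as the answer stays yes. ∎

The embedding need not be given. Bienstock and Monma [2] find in $2^{O(h)}n$ time an embedding in which $h$ faces cover a given vertex set, if one exists.

**Corollary 2.** The disjoint paths problem on undirected planar graphs is FPT when parameterized by the minimum, over all embeddings, of the number of faces needed to cover the terminals.

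## 6 Conclusions

We have shown that the number of terminal faces suffices as a parameter for disjoint paths in undirected planar graphs. Our function $F$ is a tower of exponentials of constant height, and we have not tried to optimize it. The main open problem is whether $2^{h^{O(1)}}n^{O(1)}$ time is possible, as it is for non-crossing walks.

Several extensions are also of interest. Schrijver's algorithm handles disjoint trees, whereas our bands consist of paths. On surfaces of positive genus, the parity of a loop is no longer determined by the terminals, so rerouting would have to keep track of it.

## References

1. Bell, D.E.: A theorem concerning the integer lattice. Stud. Appl. Math. 56 (1977)
2. Bienstock, D., Monma, C.L.: On the complexity of covering vertices by faces in a planar graph. SIAM J. Comput. 17 (1988)
3. Cavallaro, D., Gorsky, M., Kreutzer, S., Thilikos, D.M., Wiederrecht, S.: Optimal bounds for the $k$-disjoint paths problem. arXiv:2605.14902 (2026)
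4. Cho, K., Oh, E., Oh, S.: Parameterized algorithm for the disjoint path problem on planar graphs: exponential in $k^2$ and linear in $n$. In: SODA (2023)
5. Cho, K., Oh, E., Wiederrecht, S.: Linear-time FPT algorithm for surface disjoint paths via surface cutting. arXiv:2609.29324 (2026)
6. Culler, M., Morgan, J.W.: Group actions on $\mathbb R$-trees. Proc. London Math. Soc. 55 (1987)
7. Cygan, M., Marx, D., Pilipczuk, M., Pilipczuk, M.: The planar directed $k$-vertex-disjoint paths problem is fixed-parameter tractable. In: FOCS (2013)
8. Diekert, V., Robson, J.M.: Quadratic word equations. In: Jewels are Forever. Springer (1999)
9. Doignon, J.-P.: Convexity in cristallographical lattices. J. Geom. 3 (1973)
10. Erickson, J., Nayyeri, A.: Shortest non-crossing walks in the plane. In: SODA (2011)
11. Frank, A., Schrijver, A.: Vertex-disjoint simple paths of given homotopy in a planar graph. In: Polyhedral Combinatorics, DIMACS Series 1 (1990)
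12. Kisfaludi-Bak, S., Nederlof, J., van Leeuwen, E.J.: Nearly ETH-tight algorithms for planar Steiner tree with terminals on few faces. ACM Trans. Algorithms 16 (2020)
13. Knuth, D.E.: A generalization of Dijkstra's algorithm. Inf. Process. Lett. 6 (1977)
14. Lenstra, H.W.: Integer programming with a fixed number of variables. Math. Oper. Res. 8 (1983)
15. Lokshtanov, D., Misra, P., Pilipczuk, M., Saurabh, S., Zehavi, M.: An exponential time parameterized algorithm for planar disjoint paths. In: STOC (2020)
16. Lynch, J.F.: The equivalence of theorem proving and the interconnection problem. ACM SIGDA Newsletter 5 (1975)
17. Marx, D.: A tight lower bound for planar multiway cut with fixed number of terminals. In: ICALP (2012)
18. Pandey, S., van Leeuwen, E.J.: Planar multiway cut with terminals on few faces. arXiv:2506.23399 (2025)
19. Robertson, N., Seymour, P.D.: Graph minors. VI. Disjoint paths across a disc. J. Comb. Theory B 41 (1986)
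20. Robertson, N., Seymour, P.D.: Graph minors. XIII. The disjoint paths problem. J. Comb. Theory B 63 (1995)
21. Scarf, H.E.: An observation on the structure of production sets with indivisibilities. Proc. Natl. Acad. Sci. USA 74 (1977)
22. Schaefer, M., Sedgwick, E., Štefankovič, D.: Algorithms for normal curves and surfaces. In: COCOON (2002)
23. Schrijver, A.: Disjoint homotopic paths and trees in a planar graph. Discrete Comput. Geom. 6 (1991)
24. Schrijver, A.: Finding $k$ disjoint paths in a directed planar graph. SIAM J. Comput. 23 (1994)
25. Verbeek, H.: Disjoint paths and directed Steiner tree on planar graphs with terminals on few faces. Thesis, Utrecht University (2022)

## A Additional Material for Section 3

The use of group-valued potentials follows Schrijver [24]. We need two standard facts [6] about an automorphism $g$ of a tree that inverts no edge. Let $\|g\|$ be its minimum displacement, and let $C_g$ be the subtree on which the minimum is attained. Then
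$$d_T(y,gy)=\|g\|+2d_T(y,C_g)\quad\text{for all }y,$$
and if $C_g$ and $C_{g'}$ are disjoint, then
$$\|gg'\|=\|g\|+\|g'\|+2d_T(C_g,C_{g'}).$$

*Proof of Lemma 1.* (a) Given a solution, map each lifted vertex cell on a path to the midpoint of the corresponding tree edge. Map every other cell to its region. This is a potential.

Conversely, let $f$ be a potential for some model. If $f$ differs on the two sides of a lifted edge of $G$, give that edge the label of the tree edge between the two values. By equivariance this labels edges of $G$. The faces around a lifted vertex take at most two values, which are adjacent in $T$. So at most one label occurs at each vertex. Label $i$ occurs an even number of times at every vertex other than $s_i$ and $t_i$, and once at these two. The edges labeled $i$ therefore contain a path from $s_i$ to $t_i$, and these paths are vertex-disjoint.

(b) Necessity holds because every odd loop contains an idle move. For sufficiency assume (1). Following a loop many times shows that $\|g\|\le\operatorname{dist}(z,gz)$ for every face cell $z$ and every $g\in\pi$.

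We first construct an equivariant map $f$ from face cells to vertices and midpoints of $T$ with $d_T(f(z),f(z'))\le\operatorname{dist}(z,z')$. On cells that contain a gap we take $\beta$, which is allowed by (1). We then add one orbit at a time. The value of a new cell $z$ has to lie in all sets
$$B_{z'}=\{y: d_T(y,f(z'))\le\operatorname{dist}(z,z')\},\qquad Y_g=\{y:d_T(y,gy)\le\operatorname{dist}(z,gz)\},$$
where $z'$ ranges over the cells already treated and $g$ ranges over $\pi$.

The set $Y_g$ is the neighborhood of $C_g$ of radius $(\operatorname{dist}(z,gz)-\|g\|)/2$. So all these sets are nonempty subtrees of $T$ subdivided at its midpoints. They intersect pairwise:

* Two balls meet by the triangle inequality.
* The sets $B_{z'}$ and $Y_g$ meet because $\|g\|+2d_T(f(z'),C_g)\le\operatorname{dist}(z',gz')\le2\operatorname{dist}(z,z')+\operatorname{dist}(z,gz)$.
* The sets $Y_g$ and $Y_{g'}$ meet because $\|gg'\|\le\operatorname{dist}(z,gz)+\operatorname{dist}(z,g'z)$.

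Pairwise intersecting subtrees, one of which has finite diameter, have a common vertex. We take it as $f(z)$.

Next we round the midpoints, choosing the head or the tail of the edge for each orbit. Faces that share a vertex must receive values at distance at most $1$. This fails only if their values are midpoints of two adjacent edges and both are rounded away from the common end. We thus obtain a 2-SAT formula.

Suppose it is unsatisfiable. Then a cycle of $\ell$ implications passes through a literal and, after $j$ implications, through its negation. Lift the cycle and repeat it. This gives cells $z_0,z_1,\dots$, consecutive ones joined by a move. Let $y_i$ be the vertex to which the $i$-th literal rounds $f(z_i)$.

By the form of the clauses, $y_0,y_1,\dots$ is a path in $T$, and $f(z_i)$ is the midpoint of $y_iy_{i+1}$. We have $z_j=gz_0$ for some $g$, and the opposite literal there means $gy_0=y_{j+1}$. Hence the first $j$ moves form an odd loop. Take $N$ repetitions of the cycle, and join both ends to gaps by lifts of one fixed curve. Then $A(u,v)\ge N\ell-O(1)$, $|\gamma|\le N\ell+O(1)$ and $\operatorname{odd}(\gamma)\ge N$. For large $N$ this contradicts (1).

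So a valid rounding exists. The faces around each vertex now take one value or two adjacent values. We assign that value, or the midpoint, to the vertex cell. ∎

*Proof of Lemma 2.* Fix a curve from $b_1$ to every face cell of $\Sigma$. Each move then closes up to a loop and receives a word of polynomial length. Likewise, each gap receives an entry word and an exit word. The product of these words along a curve between gaps is its value under the labeling.

We build a digraph with a source, a sink, and a node for each face. It also has nodes $(z,z_0,\varepsilon)$. These record the current face $z$, the face $z_0$ at which a loop was opened, and the parity $\varepsilon$ of the number of moves and letters since then. A loop may be closed at $(z_0,z_0,1)$.

Moves have length $1$, except that a move that opens a loop has length $1/2$. The arcs that close a loop, leave the source, or enter the sink have length $0$. Source–sink walks then correspond to curves $\gamma$ with $o$ marked odd loops, and have length $|\gamma|-o/2$. Delete the nodes that lie on no such walk. Subdivide the arcs so that each carries at most one letter, and let $E$ be the number of arcs.

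A walk is *null* if its word reduces to the empty word. Null walks are generated by a context-free grammar of polynomial size, so shortest null walks between all pairs of nodes can be computed in polynomial time [13].

Form a second digraph on the source, the sink, and the arcs that carry a letter. Join two of them if a null walk leads from the first to the second, unless they carry inverse letters. The cost of this connection is the length of a shortest such null walk. If it ends in a letter arc, we add the length of that arc and subtract $1$.

Every word consists of the letters of its reduced form, separated by words that reduce to the empty word. So (1) fails if and only if the second digraph has a source–sink walk of negative cost. In that case the Bellman–Ford algorithm finds a negative simple source–sink path or a negative simple cycle. Either represents a walk of length less than $E$, and hence with fewer than $2E$ moves.

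A path gives the required curve directly. A cycle has a cyclically reduced word that exceeds its length by at least $1/2$. We repeat it $O(E)$ times and connect it to the source and the sink. ∎

## B Additional Material for Section 4

*Proof of Lemma 3.* We apply Nielsen transformations, as in [8]. Starting from the given equation and solution, we repeatedly perform the first applicable step.

1. If a variable has the empty value, erase it.
2. If both sides start with a letter, cancel these letters.
3. If both sides start with the same variable, in either direction, give it the empty value and stop. This is a smaller solution of the current equation.
4. Otherwise one side starts with a variable $X$, and the other with an item $Y$ whose value is a prefix of the value of $X$. (If $X$ occurs reversed there, we exchange the roles of $X$ and its reversal.) Substitute $YX$ for $X$, and cancel the leading $Y$ on both sides.

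The equation stays quadratic. Steps 1 and 2 decrease the number of items, and step 4 preserves it. Any solution of a later equation gives a solution of the original one by undoing the steps, with erased variables empty. Undoing only concatenates values, so it turns a smaller solution into a smaller solution. Hence we are done if step 3 ever occurs.

Otherwise the process ends with the empty equation. Let $\ell$ be the length of the word spelled by the current equation. In each step, $\ell+1$ drops by at most a factor of $2$. For step 4 this holds because $Y$ still occurs afterwards.

At most $R=(L+1)^2(B+2L)^L$ different equations can arise. If initially $\ell>r_0(L,B):=2^R$, then some equation arises twice, with only applications of step 4 in between. Each of them replaces a value by a proper factor of it. So the later solution of the repeated equation is smaller than the earlier one. Substituting it at the earlier time and undoing the preceding steps proves the lemma. ∎

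## C Additional Material for Section 5

*Proof of Lemma 9.* Let $\nu$ be the number of variables, and root each tree of $U$. Put $\Phi(p)=\sum_y\operatorname{depth}(p(y))^2$. The *parity* of $p$ is the vector of these depths modulo $2$.

Two placements of equal parity have a *midpoint*, which puts each variable at the middle vertex of the path between its two positions. Distances in a tree are jointly convex. So the left-hand side of a constraint at the midpoint is at most the average of its two values. The same holds for $\Phi$, strictly if the placements differ.

*The number of queries.* We always query a placement that minimizes $\Phi$ subject to the constraints returned so far. No placement is queried twice. Two queries cannot have both the same value of $\Phi$ and the same parity, since their midpoint would have been a better choice for the earlier one. So there are at most $2^\nu(\nu n^2+1)$ queries. It remains to solve an explicit list of constraints together with $\Phi\le b$, for each $b\le\nu n^2$.

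*Searching a subforest.* Let $S$ be a subforest that contains the roots and is closed under taking parents. Suppose it has $\ell$ leaves. Then $S$ consists of $O(\ell)$ vertical paths without inner branch vertices. Guess the path of each variable, and use its depth as an integer unknown.

Each distance is then the maximum of at most two linear functions of the unknowns. So every constraint is equivalent to a bounded number of linear inequalities. The condition $\Phi\le b$ is expressed with $\nu$ further unknowns, each bounded from below by $O(n)$ secants of the square function. Integer linear programs with a bounded number of unknowns can be solved in FPT time [14]. Hence we can search $S$ in $O(\ell)^\nu$ times FPT time.

*Small certificates.* Suppose $S$ contains no solution. By deleting constraints one at a time, we find a minimal sublist $\mathcal I$ that has no solution in $S$ with $\Phi\le b$. We claim that $|\mathcal I|\le2^\nu$, by the argument of Doignon, Bell and Scarf [9,1,21].

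For the analysis, raise the right-hand sides in $\mathcal I$ by one unit at a time, as long as no solution appears. This terminates because $\mathcal I$ is minimal. In the end, for each constraint there is a placement in $S$ with $\Phi\le b$ that violates it by exactly $1$ and satisfies all the others. If two of these placements had the same parity, their midpoint would violate each constraint by at most $1/2$. By integrality it would be a solution. This proves the claim.

*Growing the subforest.* We start with $S$ consisting of the roots. Whenever the search in $S$ fails, we compute $\mathcal I$. Call a component of $U-S$ *active* if it contains a fixed vertex of $\mathcal I$. We add to $S$ the path to a centroid of each active component. This creates a bounded number of new leaves.

Let $p$ be a solution in $U$. Then $p$ places some variable in an active component. Otherwise, move every variable to its nearest vertex of $S$. This increases no depth, no distance between variables, and no distance to a fixed vertex of $\mathcal I$. It would therefore give a solution of $\mathcal I$ in $S$ with $\Phi\le b$, which does not exist.

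So in every round some variable of $p$ either enters $S$, or the size of its component is at least halved. After $\nu(\lfloor\log_2n\rfloor+1)$ rounds, $p$ lies in $S$. If the search still fails then, there is no solution. Throughout, $\ell$ is at most a bounded multiple of $\log n$. Since $(\log n)^\nu$ is at most a bounded multiple of $n$, the whole procedure runs in FPT time. ∎
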